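\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title[Fluctuating hydrodynamics on a graph]{Non-equilibrium fluctuations
for a zero-range process on an arbitrary graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a zero-range process out of equilibrium on an arbitrary sequence
of finite connected graphs of growing size, on any diverging time scale. For
concave, convex or uniformly increasing interaction rates, we prove that the
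density fluctuations are Gaussian, with the covariance obtained by linearizing
the nonlinear heat equation of the graph. On the Sierpinski gasket the limit is
an Ornstein--Uhlenbeck process whose noise is carried by the energy measures.
\end{abstract}

\maketitle

\section{Introduction}

Put particles on the $N$ vertices of a graph, and let a vertex holding $k$
particles send one of them along each of its edges at rate $g(k)$. This is the
symmetric {\em zero-range process}. On the lattice, its density evolves on large
scales by the nonlinear heat equation $\partial_t u=\Delta\phi(u)$ \cite{KL}.
Fluctuating hydrodynamics predicts that the fluctuations of the density have size
$N^{-1/2}$ and solve
\begin{equation}
\label{spde}
\partial_t Y=\Delta\big(\phi'(u)Y\big)
+\nabla\cdot\big(\sqrt{2\phi(u)}\,\dot W\big),
\end{equation}
where $\dot W$ is a white noise. In this article we show that this prediction
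does not depend on the geometry of the graph.

Jara \cite{J} proved the hydrodynamic limit on the Sierpinski gasket, which has
neither translations nor a differentiable structure. He announced Gaussian
fluctuations in the stationary state, and he proposed general non-homogeneous
graphs as the next setting. Hydrodynamic limits have since been obtained for the
zero-range process on percolation clusters \cite{F}, for the exclusion process
in general inhomogeneous media \cite{J2}, and for exclusion with reservoirs or
reactions on the gasket \cite{CG,MT}. Fluctuations in irregular media are known
mostly in equilibrium, see \cite{GJ,CG}.

Out of equilibrium, the problem is hard already on the lattice. One needs the
{\em Boltzmann--Gibbs principle} \cite{BR}, which replaces $g$ by a linear
function of the density, under a law that is not known explicitly. For nonlinear
diffusions this was done in dimension one by Ferrari, Presutti and Vares
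\cite{FPV} and by Chang and Yau \cite{CY}. Jara and Menezes \cite{JM} treated
weakly asymmetric exclusion in dimension $d\le3$, and recently Landim and
Sethuraman \cite{LS} treated gradient exclusion processes in $d\le3$. These last
two proofs require a smooth hydrodynamic solution and a relative entropy of
order $o(\sqrt N)$. Neither is available on a general graph.

Our main result is Theorem \ref{main}. Take any sequence of finite connected
graphs with $N\to\infty$, with or without reservoirs, and speed up time by any
factor tending to infinity. Start from a product measure whose density is
bounded away from $0$ and $\infty$ and is otherwise arbitrary. Then the
Boltzmann--Gibbs principle holds, and the fluctuation field is asymptotically
the Gaussian solution of \eqref{spde} written on the graph. We assume nothing on
dimension, degrees, volume growth or heat kernels. Arbitrary conductances are
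allowed, provided the averaged return probability of one walk tends to zero.
Consequently, {\em a scaling limit for one random walk implies a non-equilibrium
central limit theorem for the interacting system}. This applies to the gasket,
and equally to tori of any dimension. To our knowledge, no such theorem was
known for a nonlinear diffusion on a fractal.

The rate $g$ is nondecreasing, and it is either concave, or convex with
$g(k+1)\le Cg(k)$ for $k\ge1$, or has increments bounded away from $0$ and
$\infty$. This includes the constant rate and all powers $g(k)=k^\alpha$,
$\alpha>0$. For other nondecreasing rates we obtain only a Gaussian concentration
inequality, and we do not treat non-monotone rates. The field is centered at its
mean, since already on the torus one expects the bias to be at least as large as
the fluctuations when $d\ge4$ (compare \cite{LS}).

The idea is to measure the effect of one additional particle. This {\em second
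class particle} is the random walk of the graph run with a random clock. The
Boltzmann--Gibbs principle follows once we know, in the energy norm, that the
clock runs at the speed $\phi'(u)$. We cannot apply an ergodic theorem, because
the environment is not stationary in space or in time. Instead we add a small
positive density of particles, whose effect is given by the hydrodynamic limit,
and we show that the effect of one particle is proportional to it. In this way
the central limit theorem is deduced from the law of large numbers.

Several ingredients come from earlier work. Deriving Gaussian fluctuations from
the homogenization of a linearized dynamics goes back to Naddaf and Spencer
\cite{NS}; see \cite{BG} for the corresponding representation in conservative
dynamics. That homogenization commutes with linearization is a theme of
\cite{AFK}. Concavity and convexity of the stationary throughput of a queueing
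network in its population are due to Shanthikumar and Yao \cite{SY}; we use a
dynamical analogue. Our $L^p$ estimate is the improved duality lemma of
\cite{CDF}. The law of large numbers that we need is proved by the $H_{-1}$-norm
method of \cite{CY,J}, together with the observation of Hermon and Salez
\cite{HS} that comparisons of one-particle Dirichlet forms pass to the
zero-range process.

The plan of the paper is the following. Section \ref{s2} introduces networks and
their Green functions. Section \ref{s3} treats the nonlinear heat equation and
its linearization. In Section \ref{s4} we define the process, state the main
theorem and reduce it to one lemma about the second class particle. Section
\ref{s5} contains the one-block estimate and the hydrodynamic limit, and Section
\ref{s6} the proof of that lemma. In the Appendix we pass to the continuum and
identify the limit on the gasket.

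\section{Networks}
\label{s2}

\subsection{The Laplacian operator}
A {\em network} is a finite set $\bar V$, divided into a set $V$ of $N$ sites and
a possibly empty boundary $B$, with conductances $c_{xy}=c_{yx}\ge0$. These
vanish if $x=y$ or if $x,y\in B$. The time scale is included in the
conductances. Sums over $x,y$ run over $\bar V$ unless indicated otherwise, and
$c_x=\sum_yc_{xy}$. A function given only on $V$ is extended by zero to $B$.

We write $\<F\>=N^{-1}\sum_{x\in V}F(x)$, $\<F,H\>=\<FH\>$ and
$\|F\|_p=\<|F|^p\>^{1/p}$. With $\nabla_{xy}F=F(y)-F(x)$, define
\[
\Delta F(x)=\sum_yc_{xy}\nabla_{xy}F\quad(x\in V),\qquad
\mc E_w(F,H)=\frac1{2N}\sum_{x,y}c_{xy}w(x)\nabla_{xy}F\,\nabla_{xy}H,
\]
where $w$ is a weight on $\bar V$. We omit $w$ when $w=1$, and $H$ when $H=F$.
For functions on $V$ we have $\mc E(F,H)=-\<F,\Delta H\>$ and
\begin{equation}
\label{square}
\frac1N\sum_{x,y}c_{xy}w(x)\nabla_{xy}(F^2)=2\mc E_w(F)+2\<w,F\Delta F\>.
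\end{equation}

We consider sequences of networks indexed by $n$, and usually omit the index.
Constants $c,C$ never depend on the network. A {\em test sequence} is a sequence
of functions $F$ on $V$ with $\|F\|_\infty+\|\Delta F\|_\infty\le C$. For such a
sequence $\mc E(F)\le C$.

\subsection{The Green function}
Let $\mc G=(1-\Delta)^{-1}$, a symmetric substochastic matrix on $V$, and let
$\|f\|_{-1}^2=\<f,\mc Gf\>=\|\mc Gf\|_2^2+\mc E(\mc Gf)$. Then
\begin{equation}
\label{dual}
\<f,F\>=\<\mc Gf,F\>+\mc E(\mc Gf,F),\qquad
\<f,F\>^2\le\|f\|_{-1}^2\big(\|F\|_2^2+\mc E(F)\big).
\end{equation}
Our only assumption on the networks is
\[
\text{\bf (N)}\qquad\qquad N\to\infty\quad\text{and}\quad
\kappa:=\frac1N\sum_{x\in V}\mc G(x,x)\to0 .
\]
The number $\kappa$ is the probability that the walk generated by $\Delta$,
started at a uniform site, is at that site at an independent exponential time of
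mean one. Connected graphs on a diverging time scale always satisfy
$\kappa\to0$ when $N\to\infty$:

\begin{proposition}
\label{conn}
If the edges with $c_{xy}\ge\theta\ge1$ connect $\bar V$, then
$\kappa\le2/N+6/\sqrt\theta$.
\end{proposition}

\begin{proof}
The number $\mc G(x,x)^{-1}$ is the minimum of $N(\|F\|_2^2+\mc E(F))$ under
$F(x)=1$. For $\ell\le N$, take a set of $\ell$ vertices containing $x$ and
connected by such edges. Every $y$ in it satisfies
$1\le2F(y)^2+2\ell\theta^{-1}N\mc E(F)$. Averaging over $y$ gives
$\mc G(x,x)\le2/\ell+2\ell/\theta$. Choose $\ell=N\wedge\lceil\sqrt\theta\rceil$.
\end{proof}

Block averages will be replaced by the following kernel. Put
$\epsilon=\sqrt\kappa$. For $x\in V$, let $R(x,\cdot)$ be the law on $\bar V$ of
the walk started at $x$ and stopped on $B$, at an independent exponential time of
mean $\epsilon$.

\begin{proposition}
\label{kernel}
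We have
\[
\frac1N\sum_{x,y\in V}R(x,y)\big\{\mathbf 1(x=y)+R(x,y)+\mc G(x,y)\big\}\le3\epsilon.
\]
Moreover, if $F:\bar V\to\bb R$ is constant on $B$, then
\[
\sum_{x\in V}\sum_yR(x,y)(\nabla_{xy}F)^2\le\epsilon\sum_{x,y}c_{xy}(\nabla_{xy}F)^2 .
\]
\end{proposition}

\begin{proof}
On $V\times V$ we have $R=(1-\epsilon\Delta)^{-1}$. As operators, $0\le R\le1$,
$0\le\mc G\le1$, $R\le\mc G/\epsilon$ and $1-R\le-\epsilon\Delta$. The first
expression is therefore at most $3N^{-1}\tr R\le3\epsilon$. For the second
inequality we may assume that $F=0$ on $B$. Since $R$ is symmetric and
substochastic on $V$, its left side is at most
$2N\<F,(1-R)F\>\le2\epsilon N\mc E(F)$.
\end{proof}

\section{The nonlinear heat equation on a network}
\label{s3}

\subsection{A linear equation with measurable coefficients}
Fix $T>0$ and a terminal time $t\in[0,T]$. Let $a_s(x)\ge0$ be measurable and
locally bounded in $s\le t$. For $f:V\to\bb R$, let $U=U[a,f]$ solve
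\[
\partial_sU+a(\Delta U+f)=0,\qquad U_t=0 .
\]
The function $m=\Delta U+f$ satisfies
\begin{equation}
\label{m}
\partial_sm+\Delta(am)=0,\qquad m_t=f,\qquad U_s=\int_s^ta_rm_r\,dr .
\end{equation}
The solution of $\partial_sv+a\Delta v=0$ with $v_t=F$ is
$v[a,F]=F+U[a,\Delta F]$, and in this case $m=\Delta v$. Let $X$ be the walk that
jumps from $x$ to $y$ at rate $a_r(x)c_{xy}$ at time $r$, stopped on $B$. Then
\begin{equation}
\label{walk}
v_s[a,F](x)=E_{s,x}F(X_t),\qquad U_s[a,f](x)=E_{s,x}\int_s^t(a_rf)(X_r)\,dr .
\end{equation}

\begin{lemma}
\label{lin}
\begin{itemize}
\item[i)] If $\partial_sv+a\Delta v=0$, then $\|v_s\|_\infty$ is nondecreasing in
$s$, and $\frac d{ds}\mc E(v_s)=2\<a_s(\Delta v_s)^2\>\ge0$.
\item[ii)] We have $\|U_s\|_\infty\le(t-s)\|f\|_\infty\sup a$ and
\[
\tfrac12\mc E(U_s)+\int_s^t\<a_rm_r^2\>dr\le\|f\|_\infty^2\int_s^t\<a_r\>dr .
\]
\item[iii)] If $f\ge0$, then $m\ge0$ and $U[a,f]$ is nondecreasing in $a$.
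\end{itemize}
\end{lemma}

\begin{proof}
The statements on sup norms follow from \eqref{walk}, and the identity in i) by
differentiation. Put $I=\int_s^t\<am^2\>$ and $A=\int_s^t\<a\>$. The derivative of
$\<f,U_s\>-\frac12\mc E(U_s)$ is $-\<a_sm_s^2\>$. Hence
$\frac12\mc E(U_s)+I=\<f,U_s\>\le\|f\|_\infty\sqrt{IA}$, which gives ii).

In reversed time, \eqref{m} is the forward equation of a killed walk, so $m\ge0$
if $f\ge0$. If $\tilde a\ge a$, then $w=U[\tilde a,f]-U[a,f]$ solves
$\partial_sw+\tilde a\Delta w+(\tilde a-a)m=0$ with $w_t=0$. The maximum
principle gives $w\ge0$.
\end{proof}

\begin{lemma}
\label{stab}
Given $0<a_-\le a_+$, there are $\vartheta\in(0,1)$ and $C$ such that, for
coefficients $a,\tilde a$ with values in $[a_-,a_+]$ and $0\le s\le t$,
\[
\|U_s[a,f]-U_s[\tilde a,f]\|_2
\le C\|f\|_\infty\Big(\int_s^t\|a_r-\tilde a_r\|_1dr\Big)^\vartheta .
\]
\end{lemma}

\begin{proof}
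Write $L^p$ for $L^p([s,t]\times V)$. Put $q=1-a_-/a_+<1$ and
\[
(\mc Th)_r=\int_r^ta_+\Delta e^{(r'-r)a_+\Delta}h_{r'}\,dr' .
\]
By Duhamel's formula,
\begin{equation}
\label{duh}
m=e^{(t-\cdot)a_+\Delta}f+\mc T\big((a/a_+-1)m\big),\qquad|a/a_+-1|\le q .
\end{equation}
The spectral theorem and Young's inequality give $\|\mc T\|_{L^2\to L^2}\le1$.

Lamberton's theorem \cite[Theorem 1]{Lam} states that a bounded analytic
semigroup on $L^2$ of a $\sigma$-finite measure space which contracts every
$L^p$, $1\le p\le\infty$, has maximal regularity: the corresponding operator
$\mc T$ is bounded on space-time $L^p$ for $1<p<\infty$. It applies to any
countable disjoint union of networks, so $\|\mc T\|_{L^4\to L^4}$ is bounded
uniformly over networks. By interpolation there is $p>2$, independent of the
network, with $q\|\mc T\|_{L^p\to L^p}\le(1+q)/2$. Thus \eqref{duh} gives
$\|m\|_{L^p}\le C\|f\|_\infty$, as in \cite{CDF}.

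Subtracting the equations \eqref{duh} for $a$ and $\tilde a$, we get
$\|m-\tilde m\|_{L^2}\le C\|(a-\tilde a)m\|_{L^2}$. The same bound then holds for
$\|am-\tilde a\tilde m\|_{L^2}$. Now use \eqref{m} and H\"older's inequality,
with $\vartheta=1/2-1/p$.
\end{proof}

\subsection{The nonlinear equation and its linearization}
Let $\phi:[0,\infty)\to[0,\infty)$ be smooth, with $\phi(0)=0$ and $\phi'>0$. Fix
$0<\rho_-\le\rho_+$. On each network take any profile
$u_0:\bar V\to[\rho_-,\rho_+]$, and let $u$ solve
\begin{equation}
\label{heat}
\partial_tu=\Delta\phi(u)\ \text{ in }V,\qquad u_t=u_0\ \text{ on }B .
\end{equation}
By the maximum principle, $\rho_-\le u\le\rho_+$. We also fix
$\psi:\bar V\to[\phi(\rho_-),\phi(\rho_+)]$ with $\Delta\psi=0$ in $V$ and
$\psi=\phi(u_0)$ on $B$. The linearized equation acts on test functions by
\[
S_{s,t}F=v_s[\phi'(u),F] .
\]

For $\tilde u_s:V\to[0,\infty)$, let $\tilde u_r$ solve \eqref{heat} from
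$\tilde u_s$ at time $s$, with the same boundary values. Given $f$, put
$\bar J(\tilde u_s)=\int_s^t\<f,\phi(\tilde u_r)\>dr$.

\begin{lemma}
\label{diff}
If $\|f\|_\infty\le1$, $\|\beta\|_\infty\le1+\rho_+$ and $\delta>0$ is small, then
\[
\big|\bar J(u_s+\delta\beta)-\bar J(u_s)-\delta\<\beta,U_s[\phi'(u),f]\>\big|
\le C\delta^{1+\vartheta}.
\]
\end{lemma}

\begin{proof}
Take $\tilde u_s=u_s+\delta\beta$. The difference $d=\tilde u-u$ solves
$\partial_rd=\Delta(\tilde ad)$, where $\tilde a=\int_0^1\phi'(u+\lambda d)d\lambda$.
Thus $\frac d{dr}\<d_r,U_r[\tilde a,f]\>=-\<f,\tilde a_rd_r\>$, and
\[
\bar J(\tilde u_s)-\bar J(u_s)=\delta\<\beta,U_s[\tilde a,f]\>.
\]
By duality with Lemma \ref{lin} i), $\|d_r\|_1\le\|d_s\|_1$. So
$\|\tilde a_r-\phi'(u_r)\|_1\le C\delta$, and Lemma \ref{stab} applies.
\end{proof}

\section{Fluctuations of the zero-range process}
\label{s4}

\subsection{The zero-range process}
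Throughout, $g:\bb N_0\to[0,\infty)$ is nondecreasing, $g(0)=0<g(1)$, and
$\sup_{k\ge1}g(k+1)/g(k)<\infty$. Put $g'(k)=g(k+1)-g(k)$. We call $g$
{\em concave} if $g'$ is nonincreasing, {\em convex} if $g'$ is nondecreasing,
and {\em uniformly increasing} if $0<\inf g'\le\sup g'<\infty$.

For $0\le\varphi<\sup g$, consider the law on $\bb N_0$ with weights
proportional to $\varphi^k/g(k)!$, where $g(k)!=g(1)\cdots g(k)$ and $g(0)!=1$. Its
mean $\rho(\varphi)$ increases from $0$ to $\infty$. Let $\phi$ be the inverse
function, $\nu_\rho$ the law with mean $\rho$, and $\chi(\rho)$ its variance. We
also write $\nu_\rho$ and $\nu_u$ for the product measures on $\bb N_0^V$ with
constant density $\rho$ and with profile $u$.

The identity $\int g(k)f(k-1)d\nu_\rho=\phi(\rho)\int f\,d\nu_\rho$ shows by
induction that $g$ has all moments. There is $q<1$ such that
\begin{equation}
\label{tail}
\nu_\rho(k)\le Cq^{k-j}\nu_\rho(j)\qquad(j\le k,\ \rho\le\rho_+).
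\end{equation}
Let $\delta_x$ be one particle at $x$, with $\delta_x=0$ for $x\in B$, and let
$D_xW(\eta)=W(\eta+\delta_x)-W(\eta)$. From \eqref{tail}, the inequality
$(f(k)-f(0))^2\le C\sum_{j<k}q^{(j-k)/2}(f(j+1)-f(j))^2$ and tensorization, we get
\begin{equation}
\label{poinc}
\Var_{\nu_{u_0}}(W)\le C\sum_{x\in V}\int(D_xW)^2d\nu_{u_0}.
\end{equation}

Put $g_x(\eta)=g(\eta(x))$ for $x\in V$ and $g_x(\eta)=\phi(u_0(x))$ for $x\in B$.
We write $g(\eta)$ for this function on $\bar V$. The zero-range process $\eta_t$
has generator
\[
LW(\eta)=\sum_{x,y}c_{xy}g_x(\eta)\big[W(\eta-\delta_x+\delta_y)-W(\eta)\big].
\]
Thus the points of $B$ are reservoirs. The number of particles up to time $T$ is
at most the initial number plus a Poisson variable. Hence there is no explosion,
and the conditional expectations below are finite. Except in Section \ref{s5},
the initial law is $\nu_{u_0}$. We use three standard facts \cite{KL,J}.

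First, the basic coupling preserves the order of any finite chain of
configurations, and does not increase the number of discrepancies. In
particular, if the initial law is stochastically dominated by $\nu_{\bar\rho}$
with $\bar\rho\ge\rho_+$, so is the law at all later times. Then all moments of
$\eta_t(x)$ and $g(\eta_t(x))$ are bounded uniformly in $t$, $x$ and the network.

Second, $\nu_*=\nu_{\rho(\psi)}$ is invariant, and
\begin{equation}
\label{shift}
g_x(\eta+\delta_x)\nu_*(\eta+\delta_x)=\psi(x)\nu_*(\eta)\qquad(x\in\bar V).
\end{equation}
Its time reversal is obtained by replacing $c_{xy}$ with $c_{xy}\psi(y)/\psi(x)$.

Third, the process started from $\eta+\delta_x$ can be realized as
$\eta_t+\delta_{X_t}$. Given the whole path $\eta_\cdot$, the second class particle
$X$ is the walk of \eqref{walk} with coefficient $a_r(x)=g'(\eta_r(x))$. We denote
this random coefficient by $g'(\eta)$.

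\subsection{The fluctuation field: heuristics and results}
Define
\[
Y_t(F)=\frac1{\sqrt N}\sum_{x\in V}F(x)\big(\eta_t(x)-\E\eta_t(x)\big).
\]
Let $\mc N^{xy}_t$ be the number of jumps from $x$ to $y$ up to time $t$, minus
its compensator $\int_0^tc_{xy}g_x(\eta_s)ds$. For a deterministic function
$v_s(x)$, put
\[
M_t(v)=\frac1{\sqrt N}\sum_{x,y}\int_0^t\nabla_{xy}v_s\,d\mc N_s^{xy}.
\]
This martingale has predictable bracket $2\int_0^t\mc E_{g(\eta_s)}(v_s)ds$. By
Dynkin's formula, the remainder
\begin{equation}
\label{BG}
Y_t(F)-Y_0(S_{0,t}F)-M_t(S_{\cdot,t}F)
\end{equation}
equals $\sqrt N\int_0^t\<g(\eta_s)-\phi'(u_s)\eta_s,\Delta S_{s,t}F\>ds$ minus its
mean. The Boltzmann--Gibbs principle asserts that it vanishes. If we may also
replace $g(\eta)$ by $\phi(u)$ in the bracket, we obtain the covariance of
\eqref{spde}, namely
\[
\mc C_{s,t}(F,H)=\<\chi(u_0)S_{0,s}F,S_{0,t}H\>
+2\int_0^{s\wedge t}\mc E_{\phi(u_r)}(S_{r,s}F,S_{r,t}H)\,dr .
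\]
By Lemma \ref{lin} i), these numbers are bounded for test sequences.

\begin{theorem}
\label{main}
Assume {\bf (N)}, and let $g$ be concave, convex or uniformly increasing. Let
$F,F_1,\dots,F_k$ be test sequences and $t,t_1,\dots,t_k\in[0,T]$.
\begin{itemize}
\item[i)] The remainder \eqref{BG} tends to zero in $L^2$.
\item[ii)] We have
$\E[Y_{t_i}(F_i)Y_{t_j}(F_j)]-\mc C_{t_i,t_j}(F_i,F_j)\to0$. Along any subsequence
on which the matrix $(\mc C_{t_i,t_j}(F_i,F_j))_{i,j}$ converges, the vector
$(Y_{t_j}(F_j))_j$ converges in law to the centered Gaussian vector with the
limiting covariance.
\item[iii)] If $g'$ is bounded, the processes $Y_\cdot(F)$ are tight in
$D([0,T],\bb R)$, with continuous limit points.
\end{itemize}
\end{theorem}

The next bound needs neither {\bf (N)} nor the three alternatives on $g$. It
shows that all moments converge in ii).

\begin{theorem}
\label{conc}
There are $c,C>0$, depending only on $g$ and $\rho_+$, such that on every network,
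for all $t\ge0$ and all $F$,
\[
\log\E e^{\lambda Y_t(F)}\le C\lambda^2\big(\|F\|_\infty^2+t\mc E(F)\big)
\qquad\text{if }|\lambda|\,\|F\|_\infty\le c\sqrt N .
\]
\end{theorem}

\begin{remark}
The condition $\kappa\to0$ cannot be dropped. Take $N/2$ disjoint edges of
conductance one, $u_0\equiv\rho$, and $F=\pm1$ at the two ends of each edge. Then
$\E[Y_0(F)Y_t(F)]$ and $\mc C_{0,t}(F,F)$ do not depend on $N$. Their second
derivatives at $t=0$ are $4\Var_{\nu_\rho}(g)$ and $4\phi'(\rho)^2\chi(\rho)$. By
the Cauchy--Schwarz inequality, these agree only if $g$ is linear.
\end{remark}

\subsection{The martingale representation}
Fix $t$ and $F$, and put
\[
W_s(\xi)=N\,\E[\<F,\eta_t\>\mid\eta_s=\xi].
\]
By the description of the second class particle,
\begin{equation}
\label{grad}
\mathsf v_s(\xi)(x):=D_xW_s(\xi)=\E\big[v_s[g'(\eta),F](x)\bigm|\eta_s=\xi\big].
\end{equation}
The martingale $W_s(\eta_s)$ is the compensated sum of its jumps, so
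\begin{equation}
\label{clark}
\sqrt N\,Y_t(F)=W_0(\eta_0)-\E W_0(\eta_0)
+\sum_{x,y}\int_0^t\nabla_{xy}\mathsf v_s(\eta_{s-}-\delta_x)\,d\mc N^{xy}_s .
\end{equation}
Theorem \ref{main} rests on the two lemmas below. The first one removes the shift
$-\delta_x$ and the rate $g_x$ from the bracket of \eqref{clark}. Say that a finite
measure $\mu$ has {\em fugacity at most $\varphi$} if
$g_x(\eta+\delta_x)\mu(\eta+\delta_x)\le\varphi\mu(\eta)$ for all $\eta$ and
$x\in\bar V$. Equivalently,
\begin{equation}
\label{fug}
\int g_x(\eta)f(\eta-\delta_x)\,d\mu\le\varphi\int f\,d\mu\qquad\text{for all }f\ge0 .
\end{equation}

\begin{lemma}
\label{l1}
If $\varphi\ge\phi(\rho_+)$, the dynamics preserves the property of having
fugacity at most $\varphi$. In particular, the law of $\eta_t$ has fugacity at most
$\phi(\rho_+)$.
\end{lemma}

\begin{proof}
Let $h=d\mu/d\nu_*$. By \eqref{shift}, the property reads
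$\psi(x)h(\eta+\delta_x)\le\varphi h(\eta)$. The density at time $t$ is
$h_t(\eta)=\E^*_\eta h(\eta_t)$, where $\E^*$ refers to the reversed process. In that
process the second class particle jumps at the rates
$g'(\eta_t(x))c_{xy}\psi(y)/\psi(x)$. Since $\psi$ is harmonic,
\[
\sum_yc_{xy}\frac{\psi(y)}{\psi(x)}\Big(\frac1{\psi(y)}-\frac1{\psi(x)}\Big)=0
\qquad(x\in V).
\]
So $1/\psi(X_t)$ is a martingale, even conditionally on the path $\eta_\cdot$.
Therefore
\[
h_t(\eta+\delta_x)=\E^*_{\eta,x}h(\eta_t+\delta_{X_t})
\le\varphi\,\E^*_{\eta,x}\frac{h(\eta_t)}{\psi(X_t)}
=\frac{\varphi\,h_t(\eta)}{\psi(x)} .\qedhere
\]
\end{proof}

\begin{lemma}
\label{l2}
Under the hypotheses of Theorem \ref{main},
\[
\E\|\mathsf v_0(\eta_0)-S_{0,t}F\|_2^2
+\int_0^t\E\,\mc E\big(\mathsf v_s(\eta_s)-S_{s,t}F\big)ds\longrightarrow0 .
\]
\end{lemma}

Lemma \ref{l2} is proved in Section \ref{s6}. Here we use it together with the
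hydrodynamic limit, Proposition \ref{hydro} below.

\begin{proof}[Proof of Theorem \ref{main}, {\rm i)} and {\rm ii)}]
Subtract $Y_0(S_{0,t}F)+M_t(S_{\cdot,t}F)$ from the representation \eqref{clark} of
$Y_t(F)$. Use \eqref{poinc} for the initial term, and the It\^o isometry and
\eqref{fug} for the integral. The second moment of \eqref{BG} is then at most $C$
times the expression in Lemma \ref{l2}. This proves i).

Next we identify the bracket. Let $v$ be a deterministic solution of
$\partial_rv+\phi'(u)\Delta v=0$ on $[s,t]$, with
$\|v_t\|_\infty+\mc E(v_t)\le C$. By \eqref{square} and Dynkin's formula,
\begin{multline*}
2\int_s^t\mc E_{g(\eta_r)-\phi(u_r)}(v_r)\,dr
=\Big[\<\eta_r-u_r,v_r^2\>-N^{-1/2}M_r(v^2)\Big]_{r=s}^{r=t}\\
-2\int_s^t\big\<g(\eta_r)-\phi(u_r)-\phi'(u_r)(\eta_r-u_r),\,v_r\Delta v_r\big\>dr .
\end{multline*}
By Lemma \ref{lin} i), $\|v_r^2\|_\infty+\mc E(v_r^2)\le C$. Also
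$\E\|\eta_0-u_0\|_{-1}^2\le C\kappa$. So the first term on the right vanishes in
$L^1$, by \eqref{dual} and Proposition \ref{hydro}. The function $v\Delta v$ is
deterministic and bounded in $L^2([s,t]\times V)$. Truncating it at height $\ell$
changes the last integral by at most $C/\ell$ in $L^1$, and the truncated integral
vanishes by Proposition \ref{hydro}. Hence the left side tends to zero in $L^1$.

By i), a linear combination $\sum_j\lambda_jY_{t_j}(F_j)$ equals $Y_0(v_0)+M_T(v)$
up to an error vanishing in $L^2$, where $v_r=\sum_{t_j\ge r}\lambda_jS_{r,t_j}F_j$.
The jumps of $M(v)$ are $O(N^{-1/2})$. By the previous paragraph, applied between
consecutive times $t_j$, its bracket at time $t$ differs from
$2\int_0^t\mc E_{\phi(u_r)}(v_r)dr$ by $o(1)$ in $L^1$. Apply the martingale central
limit theorem \cite[Theorem 7.1.4]{EK} conditionally on $\eta_0$, and Lyapunov's
theorem to $Y_0(v_0)$. The two terms are orthogonal, and they are asymptotically
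independent Gaussian variables with the required variances.
\end{proof}

\subsection{Concentration and tightness}

\begin{proof}[Proof of Theorem \ref{conc}]
We treat the more general variable $Z=N\sum_j\<F_j,\eta_{t_j}\>$. Put
$K=\sum_j\|F_j\|_\infty$. Let $v_s$ be the sum, over $t_j\ge s$, of the functions
$v_s[g'(\eta),F_j]$ with terminal time $t_j$. Suppose that
$\|v_0\|_\infty\le\ell\le K$ and $\mc E(v_s)\le e_s$ for every path. We claim that
\begin{equation}
\label{lap}
\log\E e^{\lambda(Z-\E Z)}\le C\lambda^2N\Big(\ell^2+\int_0^{\max t_j}e_s\,ds\Big)
\qquad\text{if }|\lambda|K\le c .
\end{equation}
The theorem follows from \eqref{lap} and Lemma \ref{lin} i).

Let $Z_s$ be the conditional expectation of $Z$ given the path up to time $s$. It
is the sum of the terms with $t_j<s$ and of a function $W_s(\eta_s)$. As in
\eqref{grad}, the gradient $\mathsf v_s=DW_s$ is a conditional expectation of $v_s$,
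so it obeys the same bounds.

Multiplying a measure by $e^{\lambda W}$ multiplies its fugacity bound by at most
$e^{|\lambda|\sup|DW|}$. Alternating this remark with Lemma \ref{l1}, we see that
the measure $\mu_s(\xi)=\E[e^{\lambda Z_s};\eta_s=\xi]$ has fugacity at most
$\phi(\rho_+)e^{|\lambda|K}$. It is finite for small $c$, by \eqref{tail}. The jumps
of $\lambda Z_s$ are bounded by $2c$. So It\^o's formula and \eqref{fug} give
\begin{align*}
\E e^{\lambda Z_t}
&\le\E e^{\lambda Z_0}+C\lambda^2\int_0^t\!\int\sum_{x,y}c_{xy}g_x(\xi)
\big(\nabla_{xy}\mathsf v_s(\xi-\delta_x)\big)^2\mu_s(d\xi)\,ds\\
&\le\E e^{\lambda Z_0}+C\lambda^2N\int_0^te_s\,\E e^{\lambda Z_s}\,ds .
\end{align*}
The variable $Z_0$ is a function of $N$ independent variables, $\ell$-Lipschitz in
each. For two independent copies $k,k'$ of one of them, \eqref{tail} gives
$E\cosh(\lambda\ell(k-k'))\le e^{C\lambda^2\ell^2}$. Revealing the variables one by
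one and symmetrizing, we get $\E e^{\lambda(Z_0-\E Z)}\le e^{C\lambda^2\ell^2N}$.
Gronwall's inequality gives \eqref{lap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, {\rm iii)}]
Apply \eqref{lap} to $Z=N\<F,\eta_t-\eta_s\>$. For $r\in(s,t]$ we have
$\mc E(v_r)\le\mc E(F)$. Since $v_s=U_s[g'(\eta),\Delta F]$, Lemma \ref{lin} gives
$\|v_r\|_\infty+\mc E(v_r)\le C(t-s)$ for $r\le s$. Therefore
$\log\E e^{\lambda(Y_t(F)-Y_s(F))}\le C\lambda^2(t-s)$ for $|\lambda|\le c\sqrt N$,
and
\[
\E\big(Y_t(F)-Y_s(F)\big)^4\le C(t-s)^2\qquad\text{if }t-s\ge1/N .
\]

Write $Y_t(F)=Y_0(F)+M_t(F)+A_t$. The martingale has jumps $O(N^{-1/2})$, and the
derivative of its bracket is bounded in $L^2$. Hence it is tight with continuous
limit points, and by Burkholder's inequality it satisfies the displayed bound. So
$A$ satisfies it too. Since $A_t$ is $\sqrt N\int_0^t\<g(\eta_r),\Delta F\>dr$ minus
its mean, we also have $\E(A_t-A_s)^4\le CN^2(t-s)^4$. This extends the bound for
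$A$ to $t-s\le1/N$, and Kolmogorov's criterion finishes the proof.
\end{proof}

\section{The one-block estimate}
\label{s5}

We need the hydrodynamic limit for a random initial profile, which may be
correlated with the initial configuration. In this section $(\eta_0,u_0)$ is a
random pair, with the same deterministic boundary values as before. Given the
pair, $\eta_t$ is the zero-range process and $u_t$ solves \eqref{heat}. We call a
sequence of pairs {\em admissible} if, for some fixed $\bar\rho\ge\rho_+$, the law
of $\eta_0$ is dominated by $\nu_{\bar\rho}$, $0\le u_0\le\bar\rho$, and
$\E\|\eta_0-u_0\|_{-1}^2\to0$.

Let $G_t(x)$ and $H_t(x)$ be deterministic, measurable and uniformly bounded. Put
\[
\Theta_t=\<G_t,g(\eta_t)-\phi(u_t)\>+\<H_t,\eta_t-u_t\> .
\]

\begin{proposition}
\label{hydro}
Assume {\bf (N)}. For admissible pairs, $\E\|\eta_t-u_t\|_{-1}^2\to0$ for each
$t\le T$, and $\E\int_0^T\Theta_t^2dt\to0$.
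\end{proposition}

\subsection{Local equilibrium}
Define $\gamma_t(x)=\sum_yR(x,y)g_y(\eta_t)$ and $w_t=\mc G(\eta_t-u_t)$, and put
\[
\Xi_t(x)=\big(t,u_t(x),G_t(x),H_t(x),\gamma_t(x),w_t(x),\Theta_t\big).
\]
Choose $(t,x)$ uniformly in $[0,T]\times V$, independently of the process. The
random vector $(\eta_t(x),\Xi_t(x))$ has bounded moments of all orders, and so does
$g(\eta_t(x))$. Pass to a subsequence along which the vector converges in law.
Denote the limit by $(k,\Xi)$, with $\Xi=(\tau,u,G,H,\gamma,w,\Theta)$, and the
corresponding expectation by $\mathsf E$.

\begin{lemma}[One-block]
\label{one}
Almost surely $\gamma\le\phi(\bar\rho)$, and the conditional law of $k$ given $\Xi$
is $\nu_{\rho(\gamma)}$.
\end{lemma}

\begin{proof}
The variable $\gamma_t(x)$ is an increasing function of $\eta_t$. Under
$\nu_{\bar\rho}$ it has mean at most $\phi(\bar\rho)$ and variance at most
$C\sum_{y\in V}R(x,y)^2$. Proposition \ref{kernel} gives the first claim.

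Condition on $(\eta_0,u_0)$. Let $h_t$ be the density of the conditional law of
$\eta_t$ with respect to $\nu_*$, and put $r_t(\eta,x)=h_t(\eta+\delta_x)^{1/2}$.
This function of $x$ is constant on $B$. By \eqref{shift}, the entropy production
inequality \cite[Appendix 1.9]{KL} reads
\begin{equation}
\label{ent}
\int_0^T\!\!\int\sum_{x,y}c_{xy}\psi(x)(\nabla_{xy}r_t)^2d\nu_*\,dt
\le-\log\nu_*(\eta_0)\le C\sum_{x\in V}\big(1+\eta_0(x)^2\big).
\end{equation}
In the last step we used $g(j)\le C^j$. The right side has expectation $O(N)$.

Let $\Psi(k,\Xi)$ be bounded, and Lipschitz in $\Xi$ uniformly in $k$. Under the
conditioning, $\Psi(\eta_t(x),\Xi_t(x))$ is a function $f_x(\eta_t)$ of the
configuration, for each $t$. Since $R\psi=\psi$ on $V$, \eqref{shift} gives
\begin{multline}
\label{stein}
\sum_{x\in V}\int\Big\{g_xf_x(\eta-\delta_x)
-\sum_yR(x,y)g_yf_x(\eta-\delta_y)\Big\}h_t\,d\nu_*\\
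=\sum_{x\in V}\sum_yR(x,y)\psi(y)\int f_x\,\big(r_t(\eta,x)^2-r_t(\eta,y)^2\big)d\nu_* .
\end{multline}
Integrate in time and take expectations. Factor the difference of squares and use
the Cauchy--Schwarz inequality. The factor with differences is
$O(\sqrt{\epsilon N})$, by Proposition \ref{kernel} and \eqref{ent}. The factor with
sums is $O(\sqrt N)$, because $\psi(y)\int r_t(\eta,y)^2d\nu_*$ is the conditional
mean of $g_y(\eta_t)$. So the result is $o(N)$.

Removing a particle from $y\in V$ changes $\gamma_t(x)$ by at most $R(x,y)g_y$,
changes $w_t(x)$ by $\mc G(x,y)$, and changes $\Theta_t$ by at most $C(1+g_y)/N$. It
changes $\eta_t(x)$ only if $y=x$. By Proposition \ref{kernel} and the moment
bounds, we may therefore replace the braces in \eqref{stein} by
\[
g(\eta_t(x))\Psi\big(\eta_t(x)-1,\Xi_t(x)\big)-\gamma_t(x)\Psi\big(\eta_t(x),\Xi_t(x)\big),
\]
with an expected error $o(N)$. In the limit,
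$\mathsf E[g(k)\Psi(k-1,\Xi)]=\mathsf E[\gamma\Psi(k,\Xi)]$. Thus
$g(j+1)\mathsf P(k=j+1\mid\Xi)=\gamma\,\mathsf P(k=j\mid\Xi)$ for all $j$, which
characterizes $\nu_{\rho(\gamma)}$.
\end{proof}

\subsection{The $H_{-1}$-norm method}

\begin{proof}[Proof of Proposition \ref{hydro}]
We remove the self-interaction of the particles from the norm, and define
\[
Q=\|\eta-u\|_{-1}^2-\frac1N\sum_{x\in V}\mc G(x,x)\eta(x).
\]
Then $ND_yQ=2w(y)$ exactly. For this reason the Laplacian of
$x\mapsto\mc G(x,x)$, which is the main difficulty in \cite{J}, does not appear.
Using $\Delta\mc G=\mc G-1$ and $g(\eta)=\phi(u)$ on $B$, we get
\[
(\partial_t+L)Q=2\big\<g(\eta)-\phi(u),\,w-\eta+u\big\>
+\frac2N\sum_{x\in V}\big(1-\mc G(x,x)\big)g(\eta(x)).
\]
The terms containing $\mc G(x,x)$, here and in $Q$, have expectation $O(\kappa)$.

Take any subsequence as in Lemma \ref{one}. Under $\nu_{\rho(\gamma)}$, the mean of
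$g(k)$ is $\gamma$ and the mean of $kg(k)$ is $\gamma(\rho(\gamma)+1)$. Hence
$\E\|\eta_t-u_t\|_{-1}^2$, which is bounded, converges to
\[
e(t)=2T\,\mathsf E\big[\mathbf 1(\tau\le t)(\gamma-\phi(u))(w-\rho(\gamma)+u)\big].
\]
Let $\Lambda$ be the Lipschitz constant of $\phi$ on $[0,\bar\rho]$. Then
$(\gamma-\phi(u))(\rho(\gamma)-u)\ge(\gamma-\phi(u))^2/\Lambda$. Since
$\|w_t\|_2\le\|\eta_t-u_t\|_{-1}$, we obtain
\[
e(t)+\frac T\Lambda\mathsf E\big[\mathbf 1(\tau\le t)(\gamma-\phi(u))^2\big]
\le\Lambda T\,\mathsf E\big[\mathbf 1(\tau\le t)w^2\big]\le\Lambda\int_0^te(s)ds .
\]
By Gronwall's inequality, $e=0$ and $\gamma=\phi(u)$. Finally,
$T^{-1}\E\int_0^T\Theta_t^2dt$ converges to
$\mathsf E[\Theta\{G(g(k)-\phi(u))+H(k-u)\}]$, which is zero by conditioning on $\Xi$.
\end{proof}

\section{The second class particle}
\label{s6}

In this section we prove Lemma \ref{l2}. The hypotheses of Theorem \ref{main} are
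in force, the terminal time $t$ is fixed, and $f$ is any sequence of deterministic
functions with $0\le f\le1$.

\subsection{Differentiating the hydrodynamic limit}
Fix $s\in[0,t]$, and define
\[
J(\xi)=\E\Big[\int_s^t\<f,g(\eta_r)\>dr\Bigm|\eta_s=\xi\Big].
\]
By \eqref{walk} and the description of the second class particle,
\begin{equation}
\label{DJ}
\mathsf U(\xi)(x):=ND_xJ(\xi)=\E\big[U_s[g'(\eta),f](x)\bigm|\eta_s=\xi\big].
\end{equation}
We abbreviate $\mathsf U=\mathsf U(\eta_s)$ and $\bar U=U_s[\phi'(u),f]$.

\begin{proposition}
\label{key}
We have $\E\|\mathsf U-\bar U\|_1\to0$.
\end{proposition}

\begin{proof}
Proposition \ref{hydro}, started at time $s$, shows that
$\E[J(\xi)-\bar J(\tilde u)]\to0$ for every admissible pair $(\xi,\tilde u)$. The
same proposition, started at time $0$, shows that $(\eta_s,u_s)$ is admissible. We
perturb this pair in two ways. The parameter $\delta>0$ is small and fixed while
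$n\to\infty$, and tends to zero afterwards.

{\em Adding particles.} Let $\beta\in\{0,1\}^V$ be any function of $\eta_s$. Let
$\omega(x)$ be Bernoulli variables of mean $\delta$, independent of each other and
of $\eta_s$, and put $\zeta=\beta\omega$. Then
$\E\|\zeta-\delta\beta\|_{-1}^2\le\kappa$.

The law of $\eta_s+\zeta$ is dominated by the product measure with marginal
$\pi(k)=(1-\delta)\nu_{\rho_+}(k)+\delta\nu_{\rho_+}(k-1)$. With $\varphi=\phi(\rho_+)$,
\[
\frac{g(k+1)\pi(k+1)}{\pi(k)}
=\varphi\Big(1+\frac{\delta g'(k)}{(1-\delta)\varphi+\delta g(k)}\Big).
\]
This is bounded in $k$, and it is at most $\varphi+C\delta$ if $g$ is bounded. So it
is at most $\phi(\bar\rho)$ for some $\bar\rho$, and then $\pi$ is dominated by
$\nu_{\bar\rho}$. Thus $(\eta_s+\zeta,u_s+\delta\beta)$ is admissible. By Lemma
\ref{diff},
\begin{equation}
\label{add}
\E\big[J(\eta_s+\zeta)-J(\eta_s)\big]=\delta\E\<\beta,\bar U\>+O(\delta^{1+\vartheta})+o(1).
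\end{equation}
Note also that $\E\<\zeta,\mathsf U\>=\delta\E\<\beta,\mathsf U\>$.

{\em Removing particles.} Select each particle of $\eta_s$ independently with
probability $\delta$, and let $\zeta^*$ be the selected configuration. Then
$\E\|\zeta^*-\delta\eta_s\|_{-1}^2\le C\kappa$, so the pair
$(\eta_s-\zeta^*,(1-\delta)u_s)$ is admissible. Hence
\begin{equation}
\label{rem}
\E\big[J(\eta_s)-J(\eta_s-\zeta^*)\big]=\delta\<u_s,\bar U\>+O(\delta^{1+\vartheta})+o(1).
\end{equation}
We claim that
\begin{equation}
\label{thin}
\E\<\zeta^*,\mathsf U\>=\delta\E\<\eta_s,\mathsf U\>=\delta\E\<u_s,\mathsf U\>+o(1).
\end{equation}
Indeed, Lemma \ref{lin} ii) gives $\E\mc E(\mathsf U)\le C$. Together with the bound
$U^2\le\int a\,\int am^2$ and H\"older's inequality, it also gives
$\E\<\mathsf U^{3/2}\>\le C$. For $w=\mc G(\eta_s-u_s)$ we have
$\E[\mc E(w)+\<w^2\>]\to0$ and $\E\<w^4\>\le C$, hence $\E\<|w|^3\>\to0$. Now
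\eqref{thin} follows from the identity in \eqref{dual}.

{\em Concave rates.} By \eqref{DJ}, the basic coupling and Lemma \ref{lin} iii),
$\mathsf U(\xi)$ is nonincreasing in $\xi$. Adding particles one at a time, we get
\begin{equation}
\label{cave}
J(\eta_s+\zeta)-J(\eta_s)\le\<\zeta,\mathsf U\>,\qquad
J(\eta_s)-J(\eta_s-\zeta^*)\ge\<\zeta^*,\mathsf U\>.
\end{equation}
Use the first inequality and \eqref{add} with $\beta=\mathbf 1(\mathsf U<\bar U)$. This
gives $\E\<(\mathsf U-\bar U)_-\>\to0$. The second inequality, \eqref{rem} and
\eqref{thin} give $\limsup\E\<u_s,\mathsf U-\bar U\>\le0$. Since
$\rho_-\le u_s\le\rho_+$, it follows that $\E\<(\mathsf U-\bar U)_+\>\to0$.

{\em Convex rates.} Both inequalities in \eqref{cave} are reversed. The same
argument applies with the positive and negative parts exchanged.

{\em Uniformly increasing rates.} Let
$\eta_s=\xi^0\le\xi^1\le\dots\le\xi^\ell=\eta_s+\zeta$, where each step adds one
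particle. Run these configurations from time $s$ under the basic coupling. Define
coefficients $a^\pm$ as follows. If $\xi_r^\ell(x)=\xi_r^0(x)$, both equal
$g'(\xi_r^0(x))$. Otherwise $a^-_r(x)=\inf g'$ and $a^+_r(x)=\sup g'$. Then
$a^-\le g'(\xi^i)\le a^+$ for every $i$, and $\|a_r^+-a_r^-\|_1\le C\<\zeta\>$.

Put $\Gamma=U_s[a^+,f]-U_s[a^-,f]$. By \eqref{DJ} and Lemma \ref{lin} iii),
\[
\E\big|J(\eta_s+\zeta)-J(\eta_s)-\<\zeta,\mathsf U\>\big|\le\E\<\zeta,\Gamma\>.
\]
The function $\Gamma$ depends on $\zeta$, but $\|\Gamma\|_\infty+\mc E(\Gamma)\le C$
for every realization. So \eqref{dual} and Lemma \ref{stab} give
\[
\E\<\zeta,\Gamma\>\le\delta\E\|\Gamma\|_1+C\E\|\zeta-\delta\beta\|_{-1}
\le C\delta^{1+\vartheta}+C\sqrt\kappa ,
\]
after decreasing $\vartheta$ if necessary. Comparing with \eqref{add}, we obtain
$\E\<\beta,\mathsf U-\bar U\>\to0$ for every choice of $\beta$. Take
$\beta=\mathbf 1(\mathsf U<\bar U)$, and then $\beta=\mathbf 1(\mathsf U>\bar U)$.
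\end{proof}

\subsection{Absence of traps}
To pass to the energy norm we need a bound on $m=\Delta U[g'(\eta),f]+f$. For a
concave rate $g'$ may vanish, and the second class particle may wait a long time
under a pile. We first estimate this waiting time. Let $\hat\eta_r$, $r\in\bb R$, be
the stationary process with law $\nu=\nu_{\rho_+}$ and all reservoirs at density
$\rho_+$. It is reversible.

\begin{lemma}
\label{wait}
Let $g$ be concave. For every $p\ge1$, $x\in V$ and $r\ge0$,
\[
\E\exp\Big\{-c_x\int_0^rg'(\hat\eta_s(x))ds\Big\}\le C_p(1+c_xr)^{-p}.
\]
\end{lemma}

\begin{proof}
Let $h_r(\eta)\in[0,1]$ be this expectation given $\hat\eta_0=\eta$, and let
$I(r)=\int h_r^2d\nu$. By the Feynman--Kac formula, keeping only the edges at $x$,
\[
-\tfrac12I'(r)\ge\sum_yc_{xy}\int\Big\{g_x\big(h_r(\eta-\delta_x+\delta_y)-h_r(\eta)\big)^2
+g'(\eta(x))h_r^2\Big\}d\nu .
\]
We claim that the integral indexed by $y$ is at least
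$c\int(1+\eta(x)+\eta(y))^{-3}h_r^2d\nu$, where $\eta(y)=0$ if $y\in B$.

Let $y\in V$. Condition on $\ell=\eta(x)+\eta(y)$ and on the other sites. Then $h_r$
is a function $h$ of $k=\eta(x)$, whose law is $\pi(k)\propto1/(g(k)!g(\ell-k)!)$.
Let $k_0$ be the largest $k\le\ell$ with $g'(k)\ge g(1)(1+\ell)^{-2}$. It exists
because $g'(0)=g(1)$, and by concavity the inequality holds for all $k\le k_0$. For
$k_0\le k<\ell$,
\[
\frac{\pi(k+1)}{\pi(k)}=\frac{g(\ell-k)}{g(k+1)}\le\frac{g(\ell)}{g(k_0+1)}
\le1+\frac1{1+\ell}.
\]
So $\pi(k)\le C\pi(j)$ for $k_0\le j\le k$. For $k>k_0$ this yields
\begin{equation}
\label{path}
\pi(k)h(k)^2\le C\pi(k_0)h(k_0)^2+Ck\sum_{j\ge1}\pi(j)g(j)\big(h(j)-h(j-1)\big)^2 .
\end{equation}
Sum over $k_0<k\le\ell$, and use the lower bound on $g'(k)$ for $k\le k_0$. This
proves the claim. If $y\in B$, take $\pi=\nu_{\rho_+}$ and $k_0=0$. Then \eqref{path}
holds by \eqref{tail}, and we sum it against $(1+k)^{-3}$.

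We may assume that $c_x>0$. Put
$\omega=\sum_y(c_{xy}/c_x)(1+\eta(x)+\eta(y))^{-3}$. By Jensen's inequality,
$\int\omega^{-p}d\nu\le C_p$. Since $h_r\le1$, H\"older's inequality gives
$I^{1+1/p}\le C_p\int\omega h_r^2d\nu$. Thus $I'\le-c_xI^{1+1/p}/C_p$, and
$I(r)\le C_p(1+c_xr)^{-p}$. The lemma follows because $p$ is arbitrary.
\end{proof}

\begin{lemma}
\label{trap}
For each of the three classes of rates, $\E\int_0^t\<m_s^{3/2}\>ds\le C$.
\end{lemma}

\begin{proof}
If $g$ is convex or uniformly increasing, then $\inf g'>0$, and Lemma \ref{lin} ii)
gives a bound in $L^2$.

Let $g$ be concave. Couple the processes so that $\eta_r\le\hat\eta_r$ for $r\ge0$.
Put $a_r=g'(\eta_r)$ for $r\ge0$ and $a_r=g'(\hat\eta_r)$ for $r<0$. Then
$g'(\hat\eta)\le a\le g(1)$. Extend $m$ to negative times with this coefficient, and
let $z=am\ge0$. By Lemma \ref{lin} ii), $z$ is bounded in $L^2([-1,t]\times V)$. So
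is the Hardy--Littlewood maximal function $z^*$ of $z\mathbf 1_{[-1,t]}$, taken in the
time variable.

Fix $s\in[0,t]$ and $x$. If $c_x=0$, then $m_s(x)=f(x)$. Otherwise let
\[
\sigma=\inf\Big\{r>0:\ c_x\int_{s-r}^sa_{r'}(x)dr'\ge1\Big\}.
\]
By Lemma \ref{wait} and stationarity, all moments of $c_x\sigma$ are bounded.

Equation \eqref{m} gives $-\partial_rm_r(x)\ge-c_xa_r(x)m_r(x)$. Therefore
$m_r(x)\ge m_s(x)/e$ for $r\in[s-\sigma,s]$. If $\sigma\le1$, it follows that
\[
m_s(x)\le e\,c_x\int_{s-\sigma}^sz_r(x)dr\le e\,c_x\sigma\,z^*_s(x).
\]
If $\sigma>1$, we use $m_s(x)\le1+2c_x\|U_s\|_\infty\le1+Cc_x\sigma$. In both cases
$m_s(x)\le C(1+c_x\sigma)(1+z_s^*(x))$. The first factor is bounded in $L^6$ and the
second in $L^2$, with respect to probability, time and space. H\"older's inequality
concludes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{l2}}
Put $d_s=\mathsf v_s(\eta_s)-S_{s,t}F$, so that $\|d_s\|_\infty\le2\|F\|_\infty$.
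Recall that $v[a,F]=F+U[a,\Delta F]$. Apply Proposition \ref{key} to the positive
and negative parts of $\Delta F$, divided by a constant. This gives
$\E\|d_s\|_1\to0$ for every $s$. Hence $\E\|d_0\|_2^2\to0$ and, by dominated
convergence, $\E\int_0^t\<|d_s|^3\>ds\to0$.

On the other hand, Lemma \ref{trap}, Jensen's inequality and Lemma \ref{lin} i) give
$\E\int_0^t\<|\Delta d_s|^{3/2}\>ds\le C$. Since $\mc E(d_s)=-\<d_s,\Delta d_s\>$,
H\"older's inequality shows that $\E\int_0^t\mc E(d_s)ds\to0$. This proves Lemma
\ref{l2}, and completes the proof of Theorem \ref{main}. \qed

\appendix

\section{Scaling limits and the Sierpinski gasket}

Theorem \ref{main} does not require the networks to converge. Here we show that,
when one random walk converges, so does the covariance. We restore the index $n$.

Let $(K,\mu)$ be a probability space. For each $n$, partition $K$ into $N_n$ cells
of equal measure, labelled by the sites. We identify functions on the sites with
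step functions, and we denote by $\Pi_n$ the orthogonal projection onto these in
$L^2(\mu)$. We say that {\em the walks converge} if there is a self-adjoint operator
$\Delta\le0$ on $L^2(\mu)$ such that $e^{t\Delta_n}\Pi_n\to e^{t\Delta}$ strongly
for every $t\ge0$.

\begin{theorem}
\label{scal}
In the setting of Theorem \ref{main}, suppose that the walks converge, and that
$u_0^n\to u_0$ and $\psi_n\to\psi$ in $L^2(\mu)$. Then $u^n$ converges in
$L^2([0,T]\times K)$ to the mild solution $u$ of $\partial_tu=\Delta(\phi(u)-\psi)$.

Let $F_n$ be a test sequence with $F_n\to F$ and $\Delta_nF_n\to\Delta F$ in
$L^2(\mu)$, and let $H_n\to H$ in the same sense. For $s\le t$, let $v$ and $\tilde v$
solve $\partial_rv+\phi'(u)\Delta v=0$ with $v_s=F$ and $\tilde v_t=H$. Then
$\mc C^n_{s,t}(F_n,H_n)$ converges to
\begin{equation}
\label{cov}
\<\chi(u_0)-u_0,v_0\tilde v_0\>+\<u_s,v_s\tilde v_s\>
+\int_0^s\big\<u_r\phi'(u_r)-\phi(u_r),\,v_r\Delta\tilde v_r+\tilde v_r\Delta v_r\big\>dr .
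\end{equation}
Consequently, the variables $Y^n_t(F_n)$ converge in finite-dimensional
distributions to the centered Gaussian field with this covariance. If $g'$ is
bounded, then for any $k$ such test sequences the convergence holds in
$D([0,T],\bb R^k)$.
\end{theorem}

\begin{proof}
On each network, $\mc C^n_{s,t}$ is given exactly by \eqref{cov}. To see this,
differentiate $\<u_r,v_r\tilde v_r\>$ and use the polarized form of \eqref{square}.
It remains to pass to the limit in each term.

Extend $\phi$ affinely outside $[\rho_-,\rho_+]$, so that $0<a_-\le\phi'\le a_+$.
Let $\mc T_n$ be the operator in \eqref{duh} composed with $\Pi_n$, and let $\mc T$
be the same operator for $\Delta$. These operators and their adjoints are
contractions of space-time $L^2$. On functions $\mathbf 1_{[r,r']}\otimes h$ they are
differences of semigroups. Hence $\mc T_n\to\mc T$ and $\mc T_n^*\to\mc T^*$ strongly.

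By Duhamel's formula, $u^n$ is the fixed point of
\[
z\longmapsto e^{\cdot\,a_+\Delta_n}u_0^n+\mc T_n^*\big((\phi(z)-\psi_n)/a_+-z\big).
\]
These maps have Lipschitz constant at most $1-a_-/a_+$, and they converge pointwise.
So their fixed points converge to the fixed point $u$ of the limiting map, which is
by definition the mild solution. The same argument applied to \eqref{duh} shows that
$\Delta_nv^n\to\Delta v$ in space-time $L^2$. Then $v^n_r\to v_r$ for every $r$, by
\eqref{m}. These functions are uniformly bounded, and the same holds for $\tilde v^n$.

Finally, test the equation for $u^n$ against $\mc G_n\Pi_nh$ with $h\in L^2(\mu)$.
This shows that $u^n_s$ converges weakly for every $s$, to the weakly continuous
version of $u$. So each term of \eqref{cov} converges.
\end{proof}

For example, the theorem applies to the torus $(\bb Z/n\bb Z)^d$ with conductances
$n^2$ and smooth test functions, for every $d$.

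Now let $K$ be the Sierpinski gasket and $\mu$ its normalized Hausdorff measure. Let
the $n$-th network be the $n$-th graph approximation of $K$, with conductances $5^n$
and with the three corners as boundary. This is the model of \cite{J}. Let $\Delta$
be the Dirichlet Laplacian of $K$, normalized as the limit of $\Delta_n$. Let $\mc D$
be the set of functions in its domain with continuous Laplacian. Let $\mc E$ be the
corresponding energy form. The energy measures $\mu_{[v,\tilde v]}$ are defined by
\begin{equation}
\label{em}
2\int w\,d\mu_{[v,\tilde v]}=\mc E(wv,\tilde v)+\mc E(w\tilde v,v)-\mc E(w,v\tilde v)
\end{equation}
for all $w$ of finite energy. They are singular with respect to $\mu$ \cite{Kus}.

\begin{corollary}
Let $g$ be concave, convex or uniformly increasing, and let $u_0:K\to(0,\infty)$ be
continuous. Then the fields $Y^n_t(F)$, $F\in\mc D$, converge in the sense of Theorem
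\ref{scal} to a centered Gaussian field $Y$. In the notation of that theorem,
\[
E[Y_s(F)Y_t(H)]=\int_K\chi(u_0)v_0\tilde v_0\,d\mu
+2\int_0^s\!\!\int_K\phi(u_r)\,d\mu_{[v_r,\tilde v_r]}\,dr .
\]
\end{corollary}

\begin{proof}
Condition {\bf (N)} holds by Proposition \ref{conn}. The uniform measures on the sites
converge weakly to the non-atomic measure $\mu$. So we can choose the cells in such a
way that the restrictions of any continuous function converge to it in $L^2(\mu)$.
For $F\in\mc D$ we have $\Delta_nF-\Delta F\to0$ uniformly on the sites
\cite[Section 3.7]{Kig}. Since $\mc D$ is a core, the walks converge by the
Trotter--Kurtz theorem \cite[Theorem 1.6.1]{EK}. The functions $\psi_n$ are the
restrictions of one harmonic function $\psi$. Thus Theorem \ref{scal} applies.

It remains to rewrite \eqref{cov}. If $\Phi'=\phi$, then on each network
\[
\frac d{dr}\<\Phi(u^n_r)-\psi_nu^n_r\>=-\mc E_n\big(\phi(u^n_r)-\psi_n\big).
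\]
Energies are lower semicontinuous under convergence of the semigroups, so
$\int_0^T\mc E(\phi(u_r)-\psi)dr<\infty$. The product $v\tilde v$ vanishes at the
corners, has bounded energy, and has a time derivative in $L^2$. We may therefore use
it as a test function in the equation for $u$, which gives
\[
\frac d{dr}\<u_r,v_r\tilde v_r\>=-\mc E\big(\phi(u_r),v_r\tilde v_r\big)
-\big\<u_r\phi'(u_r),\,v_r\Delta\tilde v_r+\tilde v_r\Delta v_r\big\>.
\]
Insert this in \eqref{cov}, and use \eqref{em} with $w=\phi(u_r)$.
\end{proof}

\end{document}
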